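# MONADS, RANDOM INSTANTONS AND THE DENSITY OF HERMITIAN-YANG-MILLS CONNECTIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [T1] and [T2], C.H. Taubes discovered that the anti-self-duality equation on a closed four-manifold becomes flexible once the second Chern number is allowed to grow. One may start from any connection and cancel its self-dual curvature by grafting in many small instantons. Donaldson [D3] turned this procedure into an approximation theorem, and Gournay [Go] carried it over to pseudo-holomorphic curves.

On a compact Kähler manifold of complex dimension $n$, the corresponding equations for an $SU(r)$ connection are the Hermitian-Yang-Mills equations
$$F^{0,2}=0,\qquad \Lambda F=0.$$
The first makes the bundle holomorphic [KM]. By the theorem of Donaldson [D1], [D2] and Uhlenbeck and Yau [UY], the irreducible solutions correspond to stable bundles. For $n\ge3$ the system is overdetermined, and instantons concentrate along entire subvarieties of codimension two [Ti]. Brendle [Br] and Walpuski [Wa] have studied gluing along a given submanifold of real codimension four, and Y. Li [L1], [L2] has used monads to construct singular and bubbling solutions in three complex variables. These constructions do not start from an arbitrary connection. To our knowledge, it has been open whether the flexibility found by Taubes survives in higher dimensions. We show that it does, on every projective manifold and in every rank $r\ge n$: Hermitian-Yang-Mills connections are dense in $L^p$ among all $SU(r)$ connections exactly when $p<2$.

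Let $X\subset\mathbf{CP}^N$ be a connected projective manifold of dimension $n\ge2$, with any Kähler metric $\omega$, and fix $r\ge n$. Grafting changes the topology, so we must compare connections on different bundles. Call a closed set *negligible* if its $(2n-1)$-dimensional Hausdorff measure is zero. For unitary connections $A$ and $A'$ of rank $r$, defined outside negligible sets, put
$$d_p(A,A')=\inf_u\|u^*A'-A\|_{L^p},\qquad 1\le p<\infty,$$
where $u$ runs over the unitary isomorphisms which are defined and smooth outside a negligible set. If $A$ and $A'$ are smooth on $X$, any $u$ giving a finite norm lies in $W^{1,p}$. By Rellich's theorem, $d_p(A,A')$ then vanishes only if $A$ and $A'$ are isomorphic.

By a *pair* $(E,H)$ we mean a holomorphic vector bundle of rank $r$ on $X$ with trivial determinant, together with a smooth Hermitian metric of determinant one. Write $A_H$ for its Chern connection and $K_H=i\Lambda F_H$ for its mean curvature. We treat the two equations in turn.

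**Theorem 1** *Let $1\le p<2$, and let $A$ be a smooth connection on any $SU(r)$ bundle over $X$. Then there are pairs $(E_i,H_i)$ with $d_p(A_{H_i},A)\to0$.*

The bundle carrying $A$ need not admit a holomorphic structure. For the second equation, let $\mathcal G$ be the Green's operator of $X$, with a constant added to its kernel so that $\mathcal G(x,x')$ is comparable to $\mathrm{dist}(x,x')^{2-2n}$.

**Theorem 2** *Let $(E,H)$ be a pair, $1\le p<2$ and $1\le m<\infty$. Then there are pairs $(E_i,H_i)$ with $d_p(A_{H_i},A_H)\to0$ and $\mathcal G|K_{H_i}|\to0$ in $L^m$.*

These lead to the main result.

**Theorem 3** *Let $A$ be a smooth connection on any $SU(r)$ bundle over $X$, where $r\ge n$.*

*(i) If $1\le p<2$, there are stable holomorphic vector bundles of rank $r$ with trivial determinant whose Hermitian-Yang-Mills connections $A_i$ satisfy $d_p(A_i,A)\to0$.*

*(ii) If $p\ge2$, such a sequence can exist only when $A$ is itself Hermitian-Yang-Mills.*

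Projectivity cannot be dropped. A very general complex torus of dimension at least three has no nonzero rational $(2,2)$ class, so its $SU(r)$ Hermitian-Yang-Mills connections are all flat and reducible. The range $r\ge n$ is the one in which Maruyama [Ma] constructed stable bundles on every projective manifold. We do not treat smaller ranks. Some restriction is expected, since Hartshorne's conjecture [Ha] excludes stable bundles of rank two on $\mathbf{CP}^n$ for $n\ge7$.

Our construction places $M$ instantons of size $M^{-1/2}$ along independent random complete intersections. They are superposed by a version of the 't Hooft ansatz (see [JNR]), written in the triangular gauge of Yang [Ya], and the holomorphic structure comes from a monad of the type used in [ADHM]. As $M\to\infty$ the instantons leave behind a term of order zero in the equation. This resembles the effect of many small random obstacles on the Laplacian [RT], [PV].

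In section 2 we show how to pass from a singular monad to a vector bundle. Section 3 contains the random construction. Theorems 1 and 2 are proved in section 4, and Theorem 3 in section 5.

*Notation*

The line bundle $\mathcal O(1)$ carries the Fubini-Study metric. In normal coordinates, $\omega=i\sum dz^j\wedge d\bar z^j$, $\Delta=\sum\partial_j\partial_{\bar j}$, and $\operatorname{div}a=\sum\nabla_ja_{\bar j}$ for a $(0,1)$ form $a$. The Chern connection of $(\bar\partial+a,H)$ is $A_H+a-a^*$, and its mean curvature is
$$K_H+\operatorname{div}a+(\operatorname{div}a)^*+\sum_j[a_{\bar j},a_{\bar j}^*].\tag{1.1}$$

Green's formula reads $\psi=\psi_X-\mathcal G\Delta\psi$, where $\psi_X$ is the average of $\psi$. Put $[q]_m=\|\mathcal G|q|\|_{L^m}$, and let $\mathcal P$ be the space of functions for which all these norms are finite. We will use four elementary facts.

**(P1)** Each $[\,\cdot\,]_m$ controls the $L^1$ norm, and dominated convergence holds in $\mathcal P$. By interpolation, a bounded sequence in $\mathcal P$ which converges in $L^1$ converges in $\mathcal P$.

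**(P2)** If $0\le q\le q'+\Delta\psi$ as distributions, then $[q]_m\le[q']_m+C\|\psi\|_{L^m}$, by Green's formula.

**(P3)** If $\varrho$ is the distance to an analytic set of codimension at least two, then $\varrho^{-2}\in\mathcal P$. Indeed, for $\delta\le R$ the set $\{\varrho\le\delta\}$ meets a ball of radius $R$ in volume at most $CR^{2n-4}\delta^4$. Hence $\mathcal G\varrho^{-2}\le C(1+|\log\varrho|)$.

**(P4)** If the $\psi_i$ are bounded in every $L^m$ and the $\Delta\psi_i$ are measures of bounded mass, then the $d\psi_i$ are bounded in $L^p$ for every $p<2$. To see this, test against $\arctan\psi_i$, after regularizing, to bound $\int|d\psi_i|^2/(1+\psi_i^2)$. Then apply Hölder's inequality. This is the device of Boccardo and Gallouët [BG].

## 2. Smoothing a monad

Let $E$ have rank $r\ge n$ and trivial determinant, and let $v\in H^0(E(t))$ be transverse to the zero section. Take $D>0$ such that $\Lambda^2E^*(2D-2t)$ is globally generated. A section $\tau$ of this bundle and two sections $S=(S_1,S_2)$ of $\mathcal O(D)$ define a complex
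$$\mathcal O(-t)\xrightarrow{\ \alpha\ }B=\mathcal O(D-t)^{\oplus2}\oplus E\xrightarrow{\ \beta\ }\mathcal O(2D-t),\tag{2.1}$$
$$\alpha=(S_1,S_2,v),\qquad\beta(x_1,x_2,e)=S_2x_1-S_1x_2+\tau(v,e).$$
Away from $\{S=0\}$, its cohomology $E'$ is a bundle of rank $r$ with trivial determinant.

Suppose that $\{S=0\}$ and $\{v=0\}$ lie in an analytic set $\Sigma$ of codimension at least two. Let $\varrho$ be a regularized distance to $\Sigma$, so that $\varrho$ is smooth off $\Sigma$, comparable to the distance, and $|\nabla^j\varrho|\le C_j\varrho^{1-j}$. Call a metric $H'$ on $E'|_{X\setminus\Sigma}$ *tempered* if it is induced by a smooth semipositive Hermitian form $\tilde H$ on $B|_{X\setminus\Sigma}$ which annihilates $\alpha$ and is bounded, with its first two derivatives, by a power of $\varrho^{-1}$.

**Proposition 2.1** *Let $H'$ be tempered, with $\det H'=1$ and $|K_{H'}|\in\mathcal P$. Then there are pairs $(E_i,H_i)$ such that $|K_{H_i}|\to|K_{H'}|$ in $\mathcal P$ and $d_p(A_{H_i},A_{H'})\to0$ for every $p<2$.*

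**Proof** *Step 1.* We first perturb the complex. The zero set of $v$ is finite. Elsewhere, the sections $\tau'(v,\cdot)$ generate a twist of the annihilator of $v$, which has rank $r-1$. So for general $\tau'$, the zero set of $\tau'(v,\cdot)$ has dimension at most one. A general $S'$ has no zero on this set. Thus there are $(S',\tau')$ arbitrarily near $(S,\tau)$ for which the cohomology of (2.1) is a vector bundle on all of $X$.

Any $C^2$ metric on $B$ induces a metric on the cohomology. The cohomology is a subbundle of $B/\operatorname{im}\alpha$, and $|\alpha|\ge c|v|$. The curvature formulas for subbundles and quotients therefore give
$$K\le C|v|^{-2}I\le C\varrho^{-2}I,\tag{2.2}$$
uniformly for $(S',\tau')$ near $(S,\tau)$.

*Step 2.* Fix a smooth metric $H_B$ on $B$, inducing $H_0$ on $E'$. Put
$$\chi_\delta=\Big(\frac{\varrho^2}{\varrho^2+\delta}\Big)^J,\qquad H_B^\delta=\chi_\delta\tilde H+\delta H_B,\qquad 0<\delta<1.$$
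For a fixed large $J$, this is a $C^2$ metric on $B$ over all of $X$. On $E'$ it induces $H^\delta=\chi_\delta H'+\delta H_0$.

A sum of two metrics is the metric induced on the diagonal of a direct sum. The largest eigenvalue of its mean curvature is therefore at most the larger of those of the summands. Since $|\Delta\log\chi_\delta|\le C\varrho^{-2}$, we obtain
$$K_{H^\delta}\le(|K_{H'}|+C\varrho^{-2})I,\tag{2.3}$$
with $C$ independent of $\delta$. Moreover, the eigenvalues of $H_0^{-1}H^\delta$ and their inverses are bounded by a fixed power of $\varrho^{-1}$. This follows from temperedness, the equality $\det H'=1$, and the Łojasiewicz inequality for $\alpha$ and $\beta$.

Choose generically independent sections $e_1,\dots,e_r$ of a twist of $E$. The vectors $(0,\tau'(v,e_j),S_1'e_j)$ define generically independent sections $\tilde e_j$ of a twist of the cohomology. To a metric $\hat H$ on the cohomology we attach:

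- the positive part $Q$ of the largest eigenvalue of $K_{\hat H}$;
- the functions $\psi_0=\log\det\hat H$ and $\psi_j=\log|\tilde e_1\wedge\dots\wedge\tilde e_j|^2$;
- the connection matrix $\mathsf A$ in the Gram-Schmidt frame of the $\tilde e_j$, the twist being removed by a fixed meromorphic section.

Let $\hat H$ be induced by $H_B^\delta$. First let $(S',\tau')\to(S,\tau)$, and then let $\delta\to0$. In both limits the objects just listed, together with $d\psi_0$ and the eigenvalues of $K_{\hat H}$, converge almost everywhere. The function $Q$ converges in $\mathcal P$, by (2.2), (2.3) and (P3).

The $\psi_j$ converge in every $L^m$. In the first limit they are, up to bounded terms, combinations of logarithms of norms of holomorphic sections with nonzero limits. Such logarithms are bounded in every $L^m$. In the second limit they differ from the corresponding functions for $H_0$ by at most $C(1+|\log\varrho|)$.

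Take a diagonal sequence $(E_i,\hat H_i)$ of vector bundles along which all these quantities converge, in the stated senses, to those of $H'$. Put $H_i=(\det\hat H_i)^{-1/r}\hat H_i$.

*Step 3.* The endomorphism $Q_iI-K_{\hat H_i}$ is semipositive, with trace
$$q_i=rQ_i+\Delta\psi_{0,i}.$$
By (P2), the $q_i$ are bounded in $\mathcal P$. Since $K_{H'}$ is trace-free, $q_i\to rQ$ almost everywhere. Also $\int q_i=r\int Q_i\to r\int Q$, so $q_i\to rQ$ in $L^1$ by Scheffé's lemma. Now $K_{H_i}$ is the trace-free part of $K_{\hat H_i}$, and hence $|K_{H_i}|\le q_i$. It follows that $|K_{H_i}|\to|K_{H'}|$ in $L^1$, and then in $\mathcal P$ by (P1).

*Step 4.* Let $\Pi_j$ be the orthogonal projection onto the span of $\tilde e_1,\dots,\tilde e_j$. The Poincaré-Lelong formula gives
$$\Delta\psi_{j,i}\ge|\bar\partial\Pi_j|^2-rQ_i-C\qquad(1\le j\le r).$$
Integrating, we see that $\bar\partial\Pi_j$ is bounded in $L^2$ and that $\Delta\psi_{j,i}$ has bounded mass. The latter also holds for $j=0$, by Step 3. By (P4), all the $d\psi_{j,i}$ are bounded in $L^p$ for every $p<2$.

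The off-diagonal entries of $\mathsf A_i$ are bounded by $C\sum_j|\bar\partial\Pi_j|$. Its diagonal entries are combinations of the $(\partial-\bar\partial)\psi_{j,i}$ and of a fixed form with a simple pole, which comes from the twist. Passing from $\hat H_i$ to $H_i$ adds a multiple of $(\partial-\bar\partial)\psi_{0,i}$.

So the connection matrices of the $H_i$ are bounded in $L^p$ for every $p<2$, and they converge almost everywhere to that of $H'$. They therefore converge in each such $L^p$. Finally, replace each $H_i$ by a smooth metric of determinant one which is sufficiently close to it in $C^2$. ∎

## 3. Random instantons

Fix a pair $(E,H)$. Given $v\in H^0(E(t))$ and $\sigma\in H^0(\Lambda^2E^*(2t'))$, put $w=\sigma(v,\cdot)$ and $Y=\{w=0\}$. Off $Y$ we have a holomorphic flag $\mathbf Cv\subset\ker w\subset E$. Let $\pi_1$ and $\pi_3$ be the orthogonal projections onto $\mathbf Cv$ and $(\ker w)^\perp$, and put
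$$\pi_2=I-\pi_1-\pi_3,\qquad T=\pi_1-\pi_3.$$
Call $(v,\sigma)$ *admissible* if $v$ is transverse to zero, $\dim Y\le1$ and $\operatorname{codim}Y\ge2$.

**Lemma 3.1** *Any measurable field $(\pi_+,\pi_-)$ of mutually orthogonal rank one projections of $E$ is a limit in measure of fields $(\pi_1,\pi_3)$ arising from admissible $(v,\sigma)$.*

**Proof** By Lusin's theorem, the given field is continuous on a compact set $X_0$ of nearly full measure. Choose $t_0$ so that $E(t_0)$ and $\Lambda^2E^*(t_0)$ are globally generated, and let $\{x_j\}$ be a fine net in $X_0$.

Choose uniformly bounded sections $v_j,\sigma_j$ of these two bundles whose values at $x_j$ are $e_+$ and $e_+^*\wedge e_-^*$. Here $e_\pm$ is a unit vector in the image of $\pi_\pm(x_j)$. The associated projections equal $\pi_\pm$ at $x_j$, and are uniformly Lipschitz on a ball of fixed radius about $x_j$.

Let $\ell_j$ be a linear form whose norm attains its maximum, equal to one, at $x_j$. Set
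$$v=\sum_j\ell_j^{\,t-t_0}v_j,\qquad\sigma=\sum_j\ell_j^{\,2t-t_0}\sigma_j.$$
Almost every point of $X_0$ has a unique nearest $x_j$ in the Fubini-Study distance, and there the $j$th terms dominate as $t\to\infty$. This gives the approximation.

If $r\ge3$, a small general perturbation is admissible, by the dimension count in Step 1 of Proposition 2.1. If $r=2$, perturb $v$ and take $\sigma$ to be the trivialization of $\Lambda^2E^*$. ∎

Fix an admissible $(v,\sigma)$ and put
$$W=1+|\nabla\pi_1|^2+|\nabla\pi_3|^2+\frac{|\nabla(v\otimes w)|^2}{|v\otimes w|}.$$
The Bochner formula gives $W\le C+C\Delta(\log|v|+\log|w|+|v\otimes w|)$, so $W\in\mathcal P$ by (P2). We also have $|\operatorname{div}\bar\partial\pi_j|\le CW$, since locally each $\pi_j$ is a smooth function of the base point and of a holomorphic map to a flag manifold.

Now let $\kappa$ be a $\bar\partial$-closed $(0,1)$ form with values in $\mathcal O(-2t-2t')$, and let $\varphi\ge\frac12$ be a function, both defined on an open subset of $X\setminus Y$. Put $k=\kappa\,v\otimes w$. Since $w(v)=0$, the operator $\bar\partial+k$ is integrable. Give it the metric
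$$H'(e,e)=|\varphi^{-T/2}e|_H^2,\tag{3.1}$$
which has determinant one. The isometry $\varphi^{-T/2}$ carries $(\bar\partial+k,H')$ to $(\bar\partial+a,H)$, where
$$a=\frac{\frac12\bar\partial\varphi\,T+k}{\varphi}+\sum_{i<j}\big(\varphi^{(i-j)/2}-1\big)\pi_i\bar\partial\pi_j.\tag{3.2}$$
We have $[T,k]=2k$ and $\sum[k_{\bar j},k_{\bar j}^*]=|k|^2T$. By (1.1), the mean curvature in this gauge is
$$K'=K_H+\Big(\frac{\Delta\varphi}{\varphi}+\frac{|k|^2-|\bar\partial\varphi|^2}{\varphi^2}\Big)T+\mathcal N+\mathcal N^*+\mathcal R,\tag{3.3}$$
where
$$\mathcal N=\frac{\operatorname{div}k}{\varphi}-\frac{2\langle k,\bar\partial\varphi\rangle}{\varphi^2},\qquad
|\mathcal R|\le CW^{1/2}\,\frac{|d\varphi|+|k|}{\varphi}+CW\min(1,|\varphi-1|).$$

We next describe a single instanton. Let $l\ge1$ and $d=t+t'+l$. Let $V^0$ be the set of pairs $s=(s_1,s_2)$ of forms of degree $d$ which are transverse to zero on $X$ and have no common zero on $Y$. This set is open and of full measure. Let $g=g_s(x)$ be a positive Hermitian $2\times2$ matrix of determinant one, depending smoothly on $(s,x)$. Off $\{s=0\}$ define
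$$\phi_s=|gs|^{-2},\qquad(\xi_1,\xi_2)=\phi_s\langle g\,\cdot\,,gs\rangle,\qquad\kappa_s=\xi_1\bar\partial\xi_2-\xi_2\bar\partial\xi_1.$$
Since $\xi_1s_1+\xi_2s_2=1$,
$$\kappa_s=\bar\partial(\xi_2/s_1)=-\bar\partial(\xi_1/s_2).\tag{3.4}$$

A *law* consists of such a family $g$ and a random triple $y=(s,\ell,c)$ with the following properties. The pair $s$ has a smooth density with compact support in $V^0$. The linear form $\ell$ takes finitely many values and is independent of $s$. The complex number $c$ is bounded. We write
$$\Psi=\ell^{2l}v\otimes w,\qquad\zeta=|\Psi|,\qquad\varphi_y=\zeta\phi_s,\qquad k_y=c\,\kappa_s\Psi,$$
and we require that $\mathbf E\varphi_y\le\frac12$.

Constants below may depend on the law. Since $s(x)$ has a bounded density,
$$\mathbf E|s(x)|^{-q}\le C_q\qquad(q<4).\tag{3.5}$$
Using $s(x)$ as part of a system of coordinates on $V^0$, we also see that $\mathbf E\phi_s$ is smooth on $X$.

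Call the law *balanced* if $c$ is a fair random sign independent of $(s,\ell)$, and if, for some $\epsilon_0>0$,
$$g_s=(\det\Xi)^{1/4}\,\Xi^{-1/2}\quad\text{on }\{|s|\le\epsilon_0\},\qquad\text{where }\ \Xi_{ij}=\langle\nabla s_i,\nabla s_j\rangle.\tag{3.6}$$

**Lemma 3.2** *For a balanced law,*
$$|\Delta\phi_s|+|\operatorname{div}\kappa_s|\le C|s|^{-3},\qquad
\big||\kappa_s|^2-|\bar\partial\phi_s|^2\big|+|\langle\kappa_s,\bar\partial\phi_s\rangle|\le C|s|^{-5}.\tag{3.7}$$
*Moreover $\mathbf E\Delta\phi_s-\Delta\mathbf E\phi_s=\mu$ almost everywhere, where*
$$\mu(x)=\pi^2\,\mathbf E\big[\,|\nabla s_1\wedge\nabla s_2|(x)\ \delta_0(s(x))\big].\tag{3.8}$$
*Here $\Delta\phi_s$ is the pointwise Laplacian, and $\delta_0$ is the Dirac mass on $\mathbf C^2$.*

**Proof** On $\mathbf C^2\setminus\{0\}$, the function $\phi=|z|^{-2}$ and the form $\kappa=|z|^{-4}(\bar z_1d\bar z_2-\bar z_2d\bar z_1)$ satisfy
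$$\Delta\phi=0,\qquad\operatorname{div}\kappa=0,\qquad|\kappa|=|\bar\partial\phi|,\qquad\langle\kappa,\bar\partial\phi\rangle=0.$$
After pulling back by a holomorphic map, these identities still hold at any point where the differentials of its two components are orthogonal and of equal length.

Suppose $0<|s(x)|\le\epsilon_0$, and use normal coordinates and a normal frame at $x$. By (3.6), the holomorphic map $g_s(x)s$ has this property at $x$. So the only terms which survive in (3.7) are those in which a derivative falls on $g$ or on the metric. Each of them gains a factor of $|s|$ over the leading orders $|s|^{-4}$ and $|s|^{-6}$. Where $|s|\ge\epsilon_0$ there is nothing to prove.

On $\mathbf C^2$ we have $\Delta|z|^{-2}=-\pi^2\delta_0$. The common squared length of the two differentials above is $|\nabla s_1\wedge\nabla s_2|$. Computing the flux through small tubes, we find that the distributional Laplacian of $\phi_s$ is its pointwise Laplacian minus $\pi^2|\nabla s_1\wedge\nabla s_2|\,\delta_0(s)$. Now take expectations. ∎

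**Proposition 3.3** *Fix a law, and put $k_\infty=\mathbf Ek_y$. For $1\le p<2$ and $\epsilon>0$ there is a pair $(E_1,H_1)$ with*
$$d_p(A_{H_1},\,A_H+k_\infty-k_\infty^*)<\epsilon.$$
*If the law is balanced, then $k_\infty=0$, and for any given $m$ we can also arrange that*
$$[K_{H_1}]_m<[K_H+fT]_m+\epsilon,\qquad\text{where }f=\mu\,\mathbf E\zeta.$$

**Proof** Take independent samples $y_i=(s^i,\ell_i,c_i)$, and apply (3.1) with
$$\varphi=1-\mathbf E\varphi_y+\frac1M\sum_{i=1}^M\varphi_{y_i},\qquad k=\frac1M\sum_{i=1}^Mk_{y_i}.$$
Note that $M\varphi\ge\frac12(M+\varphi_{y_i})$ for each $i$.

*Step 1.* We identify $\bar\partial+k$ with the cohomology of a monad. Put $S_j=\prod_is^i_j$ and
$$\theta_1=\frac1M\sum_ic_i\ell_i^{2l}\frac{\xi_2^i}{s_1^i},\qquad
\theta_2=-\frac1M\sum_ic_i\ell_i^{2l}\frac{\xi_1^i}{s_2^i}.$$
By (3.4), $k=\bar\partial\theta_j\,v\otimes w$ on $\{S_j\ne0\}$. Also
$$\theta_1-\theta_2=\frac1M\sum_i\frac{c_i\ell_i^{2l}}{s_1^is_2^i}=\frac{P}{S_1S_2}$$
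for a polynomial $P$. Form (2.1) with $D=Md$ and $\tau=P\sigma$. The global generation hypothesis holds for large $M$, and almost surely $\Sigma=\{S=0\}\cup Y$ has codimension at least two.

On $\{S_j\ne0\}$ define $\Phi_j:B\to E$ by
$$\Phi_j(x_1,x_2,e)=e-\frac{x_j}{S_j}v-\theta_jw(e)v.$$
This map annihilates $\alpha$, and induces a holomorphic isomorphism from $E'$ to $(E,\bar\partial+k)$. Since $\Phi_1-\Phi_2=-v\beta/(S_1S_2)$, the two isomorphisms agree. The form
$$\tilde H=\Phi^*H',\qquad\Phi=|S|^{-2}\big(|S_1|^2\Phi_1+|S_2|^2\Phi_2\big),$$
is smooth off $\Sigma$. By the Łojasiewicz inequality, it and its derivatives grow at most polynomially near $\Sigma$. Thus $H'$ is tempered.

*Step 2.* The quantities $\varphi_y$, $d\varphi_y$ and $k_y$ are $O(|s|^{-3})$. By (3.5) and the strong law of large numbers, at almost every point and almost surely,
$$\varphi\to1,\qquad d\varphi\to0,\qquad k\to k_\infty\qquad(M\to\infty).$$
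So $a\to k_\infty$ by (3.2).

In the balanced case, (3.7) shows that $\Delta\varphi_y$ and $\operatorname{div}k_y$ are also integrable random variables at each point off $Y$. Lemma 3.2 gives $\Delta\varphi\to f$, and the random sign gives $\operatorname{div}k\to0$. So $K'\to K_H+fT$ by (3.3). We must show that these limits hold in the required norms.

*Step 3.* There is a neighbourhood $O$ of $Y$ on which $|s|$ is bounded below for all $s$ in the support of the law. On $O$ we have $|a|^2+|K'|\le CW$, independently of $M$.

Off $O$, the function $W$ is bounded, $|\nabla\Psi|^2\le C\zeta$ and $|\Delta\zeta|\le C$. Hence, for any law,
$$|d\varphi_y|+|k_y|\le C(1+\varphi_y)|s|^{-1},\qquad
|\Delta\varphi_y|+|\operatorname{div}k_y|\le C(1+\varphi_y)|s|^{-2}.\tag{3.9}$$
It follows that $|K'|\le C_M(W+\sum_i|s^i|^{-2})$ on $X\setminus\Sigma$. In particular $|K'|\in\mathcal P$, so Proposition 2.1 applies to almost every sample.

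Put
$$\Gamma_i=\min\big(|s^i|^{-1},M^{-1}|s^i|^{-3}\big),\qquad
R_i=\min\big(|s^i|^{-2},M^{-1}|s^i|^{-3}\big).$$
Off $O$ we have $|a|\le C(1+\sum\Gamma_i)$. Integration over $\mathbf C^2$ gives $\mathbf E\Gamma_i+\mathbf E\Gamma_i^2\le C/M$ at every point. By independence,
$$\mathbf E\Big(\sum_i\Gamma_i\Big)^2\le C.\tag{3.10}$$
Thus $\mathbf E\|a\|_{L^2}^2$ is bounded, and Step 2 gives $\mathbf E\|a-k_\infty\|_{L^p}^p\to0$ for $p<2$. Choosing a suitable sample and applying Proposition 2.1 proves the first assertion.

*Step 4.* Suppose that the law is balanced. Off $O$, (3.7) gives
$$|\Delta\varphi_y|+|\operatorname{div}k_y|\le C|s|^{-3},\qquad
\big||k_y|^2-|\bar\partial\varphi_y|^2\big|+|\langle k_y,\bar\partial\varphi_y\rangle|\le C\varphi_y|s|^{-3}.$$
Expand (3.3), and use these bounds together with (3.9) on the terms involving a single sample. Since $\Gamma_i\le CR_i$, we obtain
$$|K'|\le C\Big(1+\sum_iR_i+\sum_{i\ne j}\Gamma_i\Gamma_j\Big)\quad\text{off }O.\tag{3.11}$$
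The two sums are at most $M^{-1}\sum_i|s^i|^{-3}$ and $M^{-2}\sum_{i\ne j}|s^i|^{-3}|s^j|^{-3}$. By (3.5), independence and Minkowski's inequality, their moments of order $5/4$ are bounded. So $K'$ is uniformly integrable on the product of $X$ with the probability space. Step 2 now gives
$$\mathbf E\|K'-K_H-fT\|_{L^1}\to0.\tag{3.12}$$

It remains to bound the potential of $K'$. By transversality, the integral of $\mathcal G(x,\cdot)$ over $\{|s|\le\rho\}$ is at most $C\rho^4\max(\rho,|s(x)|)^{-2}$. Summing over dyadic values of $\rho$ gives
$$\mathcal GR_i+\mathcal G(\Gamma_i^2)\le C\log\big(1+M^{-1}|s^i|^{-2}\big).$$
Since $\log^m(1+u)\le C_mu$ for $m\ge1$, every such moment of the left side is at most $C_m/M$.

We use the following consequence of the Hoffmann-Jørgensen inequality (see [LT, Theorem 6.20]). For independent random vectors $Z_i$ in a separable Banach space and $m\ge1$,
$$\mathbf E\Big\|\sum Z_i\Big\|^m\le C_m\Big(\mathbf E\Big\|\sum Z_i\Big\|\Big)^m+C_m\sum\mathbf E\|Z_i\|^m.$$
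Fix $x$. Apply this first to the numbers $\mathcal GR_i(x)$. Then apply it, using (3.10), to the vectors $\Gamma_i\in L^2(X,\mathcal G(x,x')dx')$. We find that all moments of $\mathcal G(\sum R_i)(x)$ and $\mathcal G\big((\sum\Gamma_i)^2\big)(x)$ are bounded independently of $x$ and $M$.

By (3.11) and the bound on $O$, the quantity $\mathbf E[K']_m^m$ is bounded for every $m$. Interpolating with (3.12) gives $\mathbf E[K'-K_H-fT]_m^m\to0$. For large $M$, choose a sample for which both this norm and $\|a\|_{L^p}$ are small, and apply Proposition 2.1. ∎

## 4. Correcting the two equations

To prove Theorems 1 and 2 we must choose the law. Give the forms of degree $d$ the unitarily invariant inner product for which evaluation at a point has norm one. Write $\mathbf E_0$ for expectation when $s_1,s_2$ are independent standard complex Gaussians. Then $s(x)$ is a standard Gaussian in $\mathbf C^2$, so $\mathbf E_0|s(x)|^{-2}=1$. The derivative $\nabla s(x)$ is independent of $s(x)$, and its covariance is $d$ times the covariance for $d=1$.

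Our densities will be the Gaussian density multiplied by $\chi/\mathbf E_0\chi$, where $\chi$ runs through smooth cut-off functions increasing to $1$ on $V^0$.

**Lemma 4.1** *For admissible $(v,\sigma)$, the $L^p$ closure of the set of forms $k_\infty$ contains $\kappa\,v\otimes w$ for every continuous $(0,1)$ form $\kappa$ with values in $\mathcal O(-2t-2t')$.*

**Proof** Take $g=I$, so that $\kappa_s=|s|^{-4}\,\overline{(s_1\nabla s_2-s_2\nabla s_1)}$. For forms $P,P'$ of degree $d$, let
$$c(s)=\langle s_1,P\rangle\langle s_2,P'\rangle-\langle s_2,P\rangle\langle s_1,P'\rangle.$$
Conditionally on $s(x)$, the variable $\langle s_i,P\rangle$ has mean $\overline{P(x)}s_i(x)$, and its covariance with $\nabla s_j(x)$ is $\delta_{ij}\overline{\nabla P(x)}$. Hence
$$\mathbf E_0[c\,\kappa_s]=\mathbf E_0|s|^{-2}\cdot\overline{(P\nabla P'-P'\nabla P)}=\overline{P\nabla P'-P'\nabla P}.$$
With the cut-offs inserted, the expectations converge boundedly to this form.

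By letting $c$ depend also on $\ell$, we approximate any finite linear combination of the forms $\ell^{2l}\,\overline{(P\nabla P'-P'\nabla P)}$. The condition $\mathbf E\varphi_y\le\frac12$ is met by scaling $\ell$ down and $c$ up.

Take $P=Uz_i$ and $P'=Uz_j$, where the $z_i$ are homogeneous coordinates. The powers $\ell^{2l}$ and the squares $U^2$ span all forms of their degrees. So we obtain the span of the forms
$$P_1\overline{P_2}\ \overline{(z_i\nabla z_j-z_j\nabla z_i)},\qquad\deg P_1=2l,\quad\deg P_2=2d-2.$$
These spans increase with $l$, because $\sum|z_i|^2=1$. Their union generates every fibre and is a module over the algebra generated by the functions $z_i\bar z_j$. By the Stone-Weierstrass theorem it is uniformly dense. ∎

**Proof of Theorem 1** Choose $r-1$ sections of the bundle carrying $A$ from a finite-dimensional space of smooth sections which generates it. For almost every choice they are independent outside a closed set of real codimension four, and the inverse of the norm of their wedge product is in $L^2$ by Fubini's theorem. The Gram-Schmidt process then gives a special unitary frame in which $A$ is a trace-free $L^2$ form.

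So we may start with the trivial pair in the following situation. We have a pair $(E,H)$, and an identification outside a negligible set under which $A=A_H+b$ with $b\in L^p$. Let $b_0$ be the trace-free part of $b$.

The tensors $\kappa\otimes e_+\otimes e_-^*$, with $\kappa$ of type $(0,1)$ and $e_+\perp e_-$, span the $(0,1)$ forms with trace-free values. By compactness there is $\vartheta=\vartheta(n,r)<1$ with the following property. At each point, subtracting from $b_0^{0,1}$ its orthogonal projection onto $\Lambda^{0,1}\otimes e_+\otimes e_-^*$, for suitable $e_\pm$, multiplies its norm by at most $\vartheta$.

Choose the $e_\pm$ measurably and approximate them by Lemma 3.1. Approximate the resulting projection in $L^p$ by $\kappa\,v\otimes w$, with $\kappa$ continuous. Given $\epsilon>0$, Lemma 4.1 and Proposition 3.3 now produce a new pair for which the difference $b'$ satisfies
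$$\|b_0'\|_{L^p}\le\vartheta\|b_0\|_{L^p}+\epsilon,\qquad\|b'-b'_0\|_{L^p}\le\|b-b_0\|_{L^p}+\epsilon.$$
After $j$ steps the distance to $A$ is at most $C\vartheta^j+2j\epsilon$. Choose $j$ large and then $\epsilon$ small. ∎

**Proof of Theorem 2** It suffices to show that, if $K_H\ne0$, an arbitrarily small move in $d_p$ can reduce $[K_H]_m$ by a factor which is less than one and depends only on $r$.

Let $\lambda_1\ge\dots\ge\lambda_r$ be the eigenvalues of $K_H$, and put $f_0=(\lambda_1-\lambda_r)/2$. Choose measurable, mutually orthogonal projections $\pi_+$ and $\pi_-$ onto eigenlines for $\lambda_r$ and $\lambda_1$ respectively. Since $K_H$ is trace-free,
$$|K_H+f_0(\pi_+-\pi_-)|^2=|K_H|^2-\tfrac12(\lambda_1-\lambda_r)^2\le\Big(1-\frac1{2r}\Big)|K_H|^2.$$
By Lemma 3.1, we can make $T$ close to $\pi_+-\pi_-$ in measure. In view of Proposition 3.3 and (P1), it is enough to find balanced laws for which $f$ is uniformly bounded and arbitrarily close to $f_0$ in measure.

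For the Gaussian density, (3.8) equals $\mathbf E_0|\nabla s_1\wedge\nabla s_2|=d\cdot\mu_1$, where $\mu_1$ is continuous, positive and independent of $d$. Cut off $f_0$ near $Y$ to obtain a continuous function $f_1$. Extend $f_1/(\mu_1|v||w|)$ to a continuous function $h\ge0$ on $\mathbf{CP}^N$.

As $\ell$ ranges over the unit linear forms, the normalized kernels $|\ell|^{2l}$ form an approximate identity on $\mathbf{CP}^N$ as $l\to\infty$. Taking Riemann sums and rescaling, we obtain for large $l$ a finitely valued $\ell$ such that $d\cdot\mathbf E|\ell|^{2l}$ is uniformly close to $h$. Then $d\cdot\mu_1\mathbf E\zeta$ is uniformly close to $f_1$. Also $\mathbf E\zeta=O(1/d)$, so we may assume that $\mathbf E\zeta\le\frac16$.

Now insert the cut-off $\chi$, with $\mathbf E_0\chi\ge\frac12$. If $x\notin Y$, Bertini's theorem shows that almost every $s$ with $s(x)=0$ lies in $V^0$. Hence $\mu\le2d\cdot\mu_1$, and $\mu\to d\cdot\mu_1$ off $Y$ as $\chi$ increases to $1$. This gives the required $f$.

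Finally, define $g_s$ by (3.6), and cut off its logarithm so that $g_s=I$ on $\{|s|\ge2\epsilon_0\}$. For small $\epsilon_0$ we have $\mathbf E\phi_s\le3$, and hence $\mathbf E\varphi_y\le\frac12$. ∎

## 5. Hermitian-Einstein metrics on the approximating bundles

We now prove Theorem 3. By Theorems 1 and 2 we have approximate solutions near $A$. We must show that their bundles are stable and that the exact solutions are close to them. The following estimate is a bounded version of inequalities in [UY, Lemma 4.1] and [Si].

**Lemma 5.1** *Let $(E,H)$ be a pair, and suppose that the metric $He^\eta$ has zero mean curvature. Put $a=e^{\eta/2}\bar\partial e^{-\eta/2}$. Then*
$$\int_X\frac{|a|^2}{1+|\eta|^2}+\int_X|\bar\partial\arctan\eta|^2\le C\int_X|K_H|,$$
*where $C$ depends only on $r$.*

**Proof** The hypothesis says that $K_H=\sum_j\nabla_{\bar j}(e^{-\eta}\nabla_je^\eta)$. Multiply by $\arctan\eta$, take the trace and integrate by parts. In a unitary eigenbasis of $\eta$, with $x_{ij}=\eta_i-\eta_j$, we get
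$$\int_X\sum_{i,j}\frac{\arctan\eta_i-\arctan\eta_j}{x_{ij}}\cdot\frac{e^{x_{ij}}-1}{x_{ij}}\,|(\bar\partial\eta)_{ij}|^2=-\int_X\operatorname{Tr}(K_H\arctan\eta).$$
The first quotient lies between $(1+|\eta|^2)^{-1}$ and $\min(1,\pi/|x_{ij}|)$. The upper bound is at most a constant times the second quotient, which gives the estimate for $\bar\partial\arctan\eta$. For the other term, use the lower bound together with
$$a_{ij}=\frac{1-e^{x_{ij}/2}}{x_{ij}}(\bar\partial\eta)_{ij},\qquad\Big(\frac{e^{x/2}-1}{x}\Big)^2\le\frac{e^x-1}{4x}.\qquad∎$$

**Proof of Theorem 3** (i) After a small smooth perturbation, we may assume that $A$ has no parallel endomorphisms other than scalars. Let $m=2p/(2-p)$. Theorems 1 and 2 give pairs $(E_i,H_i)$ with
$$d_p(A_{H_i},A)\to0,\qquad[K_{H_i}]_m\to0.$$
In particular $\|K_{H_i}\|_{L^1}\to0$.

We will use the following observation twice.

$(*)$ *If $\gamma_i$ are uniformly bounded Hermitian endomorphisms of $E_i$, of class $W^{1,2}$, with $\|\bar\partial\gamma_i\|_{L^2}\to0$, then a subsequence converges in measure to a constant multiple of the identity.*

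To see this, transport the $\gamma_i$ to the bundle carrying $A$ by isomorphisms which nearly realize $d_p$. They remain bounded, and $\nabla_A\gamma_i\to0$ in $L^p$. By Rellich's theorem, a subsequence converges to a parallel endomorphism.

Suppose that infinitely many $E_i$ are not stable. Each of these has a saturated subsheaf of nonnegative degree, with rank strictly between $0$ and $r$. By the Chern-Weil formula [Si, Lemma 3.2], the orthogonal projection $\Pi_i$ onto this subsheaf satisfies
$$\int_X|\bar\partial\Pi_i|^2\le\int_X\operatorname{Tr}(\Pi_iK_{H_i})\to0.$$
This contradicts $(*)$. So $E_i$ is stable for large $i$, and by [UY] it has a metric $H_ie^{\eta_i}$ of zero mean curvature, with $\operatorname{Tr}\eta_i=0$. Let $A_i$ be the Chern connection of this metric.

By Lemma 5.1 and $(*)$, after passing to a subsequence, $\arctan\eta_i$ converges in measure to a scalar. This scalar is zero, since the largest eigenvalue of $\eta_i$ is nonnegative and the smallest is nonpositive. Thus $\psi_i=\log\operatorname{Tr}e^{\eta_i}$ tends to $\log r$ in measure.

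We control $\psi_i$ by combining the inequality $\Delta\psi_i\ge-|K_{H_i}|$ of [Siu] with Green's formula, as in [We, section 4]. The inequality gives $\|\Delta\psi_i\|_{L^1}\to0$, so $\psi_i-(\psi_i)_X\to0$ in $L^1$. The averages $(\psi_i)_X$ are therefore bounded, and
$$|\eta_i|\le C\psi_i\le C\big(1+\mathcal G|K_{H_i}|\big).$$
Hence $\eta_i$ is bounded in $L^m$.

The isometry $e^{\eta_i/2}$ carries $A_i$ to $A_{H_i}+a_i-a_i^*$, with $a_i$ as in Lemma 5.1. Since $1/p=1/2+1/m$, Hölder's inequality gives
$$\|a_i\|_{L^p}\le C\,\|K_{H_i}\|_{L^1}^{1/2}\,\big\|1+|\eta_i|\big\|_{L^m}\to0.$$
Therefore $d_p(A_i,A)\to0$.

(ii) Suppose that the $A_i$ are Hermitian-Yang-Mills and that $u_i^*A_i=A+b_i$ with $b_i\to0$ in $L^2$. Each $u_i$ is bounded and lies in $W^{1,2}$, so the identity
$$F_A+d_Ab_i+b_i\wedge b_i=u_i^{-1}F_{A_i}u_i$$
holds in the sense of distributions. The right side has no $(0,2)$ part and is annihilated by $\Lambda$. The left side converges to $F_A$. Hence $A$ is Hermitian-Yang-Mills. ∎
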